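# Freiman's theorem with polynomially many translates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite subset of an abelian group with $|A+A|\le K|A|$. We prove that $A$ is covered by $K^{O_\varepsilon(1)}$ translates of a coset progression of rank at most $(1+\varepsilon)\log_2K$ and size at most $K^{O_\varepsilon(\log\log K)}|A|$. One cannot take $\varepsilon=0$, and the size bound is optimal up to the constant in the exponent. We also prove Marton's conjecture in groups of exponent $m$ with the optimal bound $K^{O(\log m)}$.

## 1. Introduction

Throughout, $A$ is a finite nonempty subset of an abelian group $G$, with
$$|A+A|\le K|A|,\qquad K\ge2,\qquad k=\log K.$$
We may assume that $A$ generates $G$. Implied constants are absolute unless they carry a subscript. We write $\ell A$ for the $\ell$-fold sumset and $c\cdot A$ for the dilate. A *progression* of rank $r$ is a set $P=\{x_0+\sum_{i\le r}n_iv_i:0\le n_i<N_i\}$, and its *volume* is $\operatorname{vol}P=\prod N_i\ge|P|$.

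### Previous results

Freiman's theorem, extended to all abelian groups by Green and Ruzsa [GR], covers $A$ by boundedly many translates of a set $H+P$, where $H$ is a finite subgroup. There are three parameters: the number of translates, the rank, and the size. The polynomial Freiman–Ruzsa (PFR) conjecture predicts the bounds $K^{O(1)}$, $O(\log K)$ and $K^{O(1)}|A|$, provided that $P$ may be a *convex* progression. Lovett and Regev [LR] showed that this fails for ordinary progressions. The best previous results are as follows.

* **Sharp rank.** In torsion-free groups, Green and Tao [GT], following Freiman and Bilu, obtained rank $\lfloor\log_2K+\varepsilon\rfloor$ and size at most $|A|$, with $\exp(CK^3\log^3K)\varepsilon^{-CK}$ translates.
* **Non-degenerate sets.** Van Hintum, Spink and Tiba [HST] showed that one progression suffices for thick sets in $\mathbb Z^r$ with doubling close to $2^r$. Van Hintum and Keevash [HK1] obtained polynomially many translates under a non-degeneracy hypothesis, with size $O_K(|A|)$.
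* **General sets.** Raghavan [Ra], improving on Sanders and Konyagin (see [Sa]), obtained $K^{O(\log\log K)}$ translates of a convex coset progression of rank $O(\log K\log\log K)$ and size $K^{O(\log\log K)}|A|$.
* **Weak PFR.** By work of Gowers, Green, Manners and Tao [GGMT1, GMT], a set $A\subset\mathbb Z^N$ is covered by $K^{O(1)}$ translates of a subspace of dimension $O(\log K)$. This gives no size bound and says nothing about subsets of $\mathbb Z$.
* **Bounded exponent.** If $mG=0$, then $A$ is covered by $K^{O(m^3)}$ cosets of a subgroup of size at most $|A|$ [GGMT2].

### New results

**Theorem A.** For every $0<\varepsilon\le1$, the set $A$ is covered by $K^{O(\varepsilon^{-2})}$ translates of $H+P$, where $H$ is a finite subgroup and $P$ is a progression with
$$\operatorname{rank}P\le(1+\varepsilon)\log_2K,\qquad |H|\operatorname{vol}P\le K^{O(\log\log 3K+1/\varepsilon)}|A|.$$

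There is no non-degeneracy hypothesis, and $H=0$ when $G$ is torsion-free. In particular, the dimension in weak PFR can be taken to be $(1+\varepsilon)\log_2K$.

**Theorem B.** If $mG=0$ with $m\ge2$, then $A$ is covered by $K^{O(1)}$ cosets of a subgroup of size at most $K^{O(\log m)}|A|$. Hence it is covered by $K^{O(\log m)}$ cosets of a subgroup of size at most $|A|$.

The main step towards Theorem A replaces the exponential growth in Plünnecke's inequality by polynomial growth, on a polynomially dense subset.

**Theorem C.** For every integer $\ell\ge2$ there is $A_0\subset A$ with $|A_0|\ge K^{-O(1)}|A|$ and
$$|\ell A_0-\ell A_0|\le(\ell\log_2K)^{O(\log K)}|A|.$$

The bounds in Theorems A and B have the right shape.

**Theorem D.**

1. For $0<\varepsilon<1/64$ there are sets $A\subset\mathbb Z^N$, with $K$ arbitrarily large, that cannot be covered by fewer than $K^{\frac12\log_2(1/\varepsilon)-2}$ affine subspaces of dimension at most $(1+\varepsilon)\log_2K$.
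2. (A consequence of [LR].) For each $C$ there are sets $A\subset\mathbb Z^N$, with $K$ arbitrarily large, for which every cover by $K^C$ translates of a progression $P$ of rank at most $C\log K$ has $\operatorname{vol}P\ge K^{\Omega_C(\log\log K)}|A|$.
3. The order $\log m$ of the exponent in Theorem B is optimal.

By part 1, the Freiman–Bilu rank $\lfloor\log_2K+\varepsilon\rfloor$ is incompatible with polynomially many translates, even for convex progressions.

We do not prove the full PFR conjecture. Theorem A attains two of its three bounds. The remaining factor $\log\log K$ can be removed only by passing to a wider class of sets, such as convex progressions.

### The method

We construct a random vector $X\in A^n$ with entropy $\log|A|-O(k)$ per coordinate, all of whose small integer combinations $\xi\cdot X$ have entropy at most $\log|A|+O(k\log n)$. For independent coordinates, Plünnecke's inequality gives only $\log|A|+O(kn)$.

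The construction increases $n$ in stages. After conditioning on a few linear forms, a form of nearly maximal entropy approximately contains all the others. We can then concatenate independent copies of $X$ while barely increasing the entropy of forms. The cost of conditioning is shared among $n$ coordinates, so it is summable as $n$ grows.

The entropy framework comes from [Ta, GMT, GGMT1]. The conditioning is related to the pinning technique of Montanari and of Raghavendra and Tan, and to generic elements in stable groups.

## 2. Entropy

All random variables have finite support. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. For $G$-valued $U,W$ with independent copies $U',W'$, put
$$\operatorname{ex}(U;W)=\mathbf H(U'+W')-\mathbf H(W)=\mathbf I(U':U'+W'),$$
$$d(U;W)=\mathbf H(U'-W')-\tfrac12\mathbf H(U)-\tfrac12\mathbf H(W).$$
Informally, $\operatorname{ex}(U;W)$ is the logarithm of the number of translates of $W$ needed to cover $U$. We write $\operatorname{ex}(U;W\mid T)$ for the average over $t$ of this quantity when both variables are conditioned on the *same* event $T=t$.

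We use the following standard facts; see [GGMT1].

* *Submodularity:* if $P$ and $Q$ each determine $R$, then $\mathbf H(R)+\mathbf H(P,Q)\le\mathbf H(P)+\mathbf H(Q)$.
* *Kaimanovich–Vershik (KV):* for independent $U,V,W$, we have $\mathbf H(U+V+W)+\mathbf H(V)\le\mathbf H(U+V)+\mathbf H(V+W)$.
* The Ruzsa distance $d$ is nonnegative, symmetric, and satisfies the triangle inequality. If $d(W;W)=0$, then $W$ is uniform on a coset.
* *Fibring:* let $\pi$ be a homomorphism and let $Z_t$ be $Z$ conditioned on $\pi Z=t$. Then $d(Z;Z)\ge d(\pi Z;\pi Z)+\mathbb E\,d(Z_t;Z_{t'})$, where $t,t'$ are independent copies of $\pi Z$.
* If $U_H$ is uniform on a finite subgroup $H$, then
$$\operatorname{ex}(W;U_H)=\mathbf H(W\bmod H)\le2d(W;U_H),\qquad\log|H|\le\mathbf H(W)+2d(W;U_H).\tag{1}$$

**Lemma 1.** The following hold, also conditionally on any $T$.

(a) $\mathbf H(U)\le\mathbf H(W)+\operatorname{ex}(U;W)$.

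(b) $\operatorname{ex}(U;W)\le\operatorname{ex}(U;V)+\operatorname{ex}(V;W)$.

(c) If $U,V$ are independent, then $\operatorname{ex}(U;W)\le\operatorname{ex}(U+V;W)\le\operatorname{ex}(U;W)+\operatorname{ex}(V;W)$.

(d) $\operatorname{ex}(\pi U;\pi W)\le\operatorname{ex}(U;W)$ for every homomorphism $\pi$.

(e) For arbitrarily coupled $U,V$, we have $\operatorname{ex}(U+V;W)\le\operatorname{ex}(U;W)+\operatorname{ex}(V;W)+\operatorname{ex}(W;W)$.

*Proof.* Adding an independent variable does not decrease entropy. Together with KV this gives (a)–(c). Part (d) is data processing. For (e), take copies $W_1,W_2$ of $W$, independent of each other and of $(U,V)$. Then
$$\mathbf H(U+V+W_1+W_2)-\mathbf H(W_1+W_2)\le\mathbf I(U,V:U+W_1,V+W_2)\le\operatorname{ex}(U;W)+\operatorname{ex}(V;W).$$
The left side is at least $\operatorname{ex}(U+V;W)-\operatorname{ex}(W;W)$. ∎

The next lemma is a variant of the entropic Balog–Szemerédi–Gowers lemma [Ta].

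**Lemma 2.** Let $S,Z,U,T$ be jointly distributed, with $S,Z,U$ taking values in $G$. Suppose that
$$\mathbf H(Z\mid T),\ \mathbf H(S-Z\mid T),\ \mathbf H(U+Z\mid T)\le F+\delta,$$
$$\mathbf H(S\mid T),\ \mathbf H(Z\mid T,S,U)\ge F-\delta.$$
Given $(T,S)$, let $Z'$ be a copy of $Z$ independent of $(U,Z)$. Then $\mathbf H(U+Z'\mid T,S)\le F+9\delta$.

*Proof.* Each of $(Z,Z')$ and $(S-Z,S-Z')$ determines $Z-Z'$, and together they determine $(S,Z,Z')$. Therefore
$$\mathbf H(Z-Z'\mid T)\le4(F+\delta)-\mathbf H(S\mid T)-2\mathbf H(Z\mid T,S)\le F+7\delta.$$
Each of $(U+Z,Z-Z')$ and $(U,Z')$ determines $U+Z'$, and together they determine $(U,Z,Z')$. Therefore, with all entropies conditional on $(T,S)$,
$$\mathbf H(U+Z')\le\mathbf H(U+Z)+\mathbf H(Z-Z')-\mathbf H(Z\mid U)\le F+9\delta.\qquad∎$$

## 3. One form absorbs all the others

A *system* is a pair of jointly distributed random variables $(X,T)$ with $X\in G^n$. Fix a $G$-valued *noise* $Y$. For $\xi\in\mathbb Z^n$ define the *form*
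$$\langle\xi\rangle=\xi\cdot X+Y,$$
where each new form uses a fresh independent copy of $Y$.

**Lemma 3.** Let $0\in B=-B\subset\mathbb Z^n$ and $\operatorname{ex}(\pm Y;Y)\le\delta$. Suppose that

(i) $\mathbf H(\langle\xi\rangle\mid T)\le F$ for all $\xi\in B+B$;

(ii) for all $\xi_1,\xi_2,\xi_3\in B$ there is $\rho\in B$ with $\mathbf H(\langle\rho\rangle\mid T,\langle\xi_1\rangle,\langle\xi_2\rangle,\langle\xi_3\rangle)\ge F-\delta$.

Take any $\zeta\in B$ for which $S=\langle\zeta\rangle$ satisfies $\mathbf H(S\mid T)\ge F-\delta$; one exists by (ii). Put $T^+=(T,S)$. Then there is a form $W$ with $F-\delta\le\mathbf H(W\mid T^+)\le F$ and
$$\operatorname{ex}(\langle\eta\rangle;W\mid T^+)\le20\delta\qquad\text{for all }\eta\in B.$$
The coefficient vector of $W$ also lies in $B$.

*Proof.* By (ii), choose $W=\langle\xi\rangle$ with $\xi\in B$ and $\mathbf H(W\mid T,S)\ge F-\delta$. Given $U=\langle\eta\rangle$, choose $Z=\langle\rho\rangle$ with $\rho\in B$ and $\mathbf H(Z\mid T,S,W,U)\ge F-\delta$.

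Each of $S-Z$, $U+Z$ and $W+Z$ is a form with coefficients in $B+B$, plus one extra independent copy of $\pm Y$. By (i) and KV, each has entropy at most $F+\delta$ given $T$.

Lemma 2 applied to $U$ gives $\operatorname{ex}(U;Z\mid T^+)\le10\delta$. Applied to $W$ in place of $U$, it gives $\operatorname{ex}(Z;W\mid T^+)\le10\delta$. Now use Lemma 1(b). ∎

**Replication.** In this situation, let $X^*\in G^{Nn}$ consist of $N$ copies of $X$ that are conditionally independent given $T^+$. The entropy per coordinate, given $T^+$, is unchanged. By Lemma 1(c),
$$\operatorname{ex}(\eta\cdot X^*+Y;W\mid T^+)\le20N\delta\qquad\text{for all }\eta\in B^N.\tag{2}$$
We regard $W$ as a form of the new system through the first copy of $X$.

## 4. Approximate modules

The first application uses no noise. For $G=\mathbb F_2^N$ it is a new proof of the theorem of [GGMT1], with a worse constant.

**Proposition 4.** Let $G$ be any finite abelian group. Suppose that a $G$-valued variable $V$ satisfies $\operatorname{ex}(qV;V)\le D$ for all $q\in\mathbb Z$. Then $d(V;U_H)=O(D)$ for some subgroup $H$.

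*Proof.* Take $Y=0$ and $B=\mathbb Z^n$. For a system, define
$$F=\max_\xi\mathbf H(\xi\cdot X\mid T),\quad h=\frac{\mathbf H(X\mid T)}n,\quad\Delta=F-h\ge0,\quad E=\max_\xi\operatorname{ex}(\xi\cdot X;V\mid T).$$
These quantities are invariant under $GL_n(\mathbb Z)$. Start with $n=144$ independent copies of $V$ and trivial $T$. Then $h=\mathbf H(V)$ and $\Delta,E\le144D$.

After a change of coordinates, any given form is a multiple of $X_n$. To *eliminate* the form, move $X_n$ from $X$ into $T$. Up to shifts determined by the new $T$, the old and new systems have the same forms. Hence $F$ and $E$ do not increase, and $\mathbf H(X\mid T)$ falls by at most $F$. After $l\le n/2$ eliminations the new parameters satisfy
$$F'\ge h'\ge\frac{nh-lF}{n-l}\ge h-\frac{2l\Delta}n\ge F-2\Delta.\tag{3}$$

We now describe one step, starting from $n\ge144$. Fix $u=\lfloor\sqrt n\rfloor$ and $\delta=2\Delta/u$. As long as some three eliminations lower the current $F$ by more than $\delta$, perform them. By (3), this happens fewer than $u$ times.

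When the process stops, Lemma 3 applies with the current value of $F$. We may choose $\zeta$ primitive, since a multiple of a form has no more entropy than the form. Passing to $T^+$ is then one further elimination. In total there have been at most $3\sqrt n\le n/4$ eliminations.

Replicate with $N=2$. By (2), (3) and Lemma 1(a),(b), the new system has
$$n^*\ge3n/2,\qquad F^*\le F+40\delta,\qquad E^*\le E+40\delta,\qquad h^*\ge h-6\Delta/\sqrt n.$$
In particular $\Delta^*\le(1+O(n^{-1/2}))\Delta$.

Iterate this step. Since $n$ grows geometrically, we have $\Delta,E=O(D)$ and $h\ge\mathbf H(V)-O(D)$ throughout, while $\delta\to0$. The form $W$ found in each step satisfies
$$\operatorname{ex}(-W;W\mid T^+)\le20\delta,\qquad\operatorname{ex}(W;V\mid T^+)=O(D),\qquad\mathbf H(W\mid T^+)\ge\mathbf H(V)-O(D).$$
By Markov's inequality, some conditional law $W_t$ has $d(W_t;W_t)=O(\delta)$ and $d(-W_t;V)=O(D)$. Since $G$ is finite, a subsequence of these laws converges. The limit has distance zero from itself, so it is uniform on a coset of the required subgroup. ∎

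## 5. Long systems inside $A$

In an infinite group we must bound the coefficients. Their range shrinks whenever we use Lemma 3, and we restore it by writing larger coefficients with two digits. From now on the noise $Y$ is uniform on $A$.

**Proposition 5.** For each integer $R\ge2$ there are a system $(X,T)$ with $X\in A^n$ and $n\ge8^R$, and a form $W$ of this system, such that

(a) $\mathbf H(X\mid T)\ge n(\log|A|-O(k))$;

(b) $\mathbf H(W\mid T)\le\log|A|+O(Rk)$;

(c) $\operatorname{ex}(\langle\eta\rangle;W\mid T)=O(k)$ whenever $\|\eta\|_\infty\le2^R$.

*Proof.* Set
$$L_0=366,\qquad n_0=6L_0^2,\qquad\beta=(2^{L_0}n_0+1)k=O(k),$$
and let $B_L=\{\xi\in\mathbb Z^n:\|\xi\|_\infty\le2^L\}$. A *state* is a system with $X\in A^n$, together with an integer $L\ge1$. Its *width*, *surplus* and *deficit* are
$$w=\max_{\xi\in B_L}\mathbf H(\langle\xi\rangle\mid T)-\log|A|\ge0,\qquad s=L-\frac w\beta,\qquad\Delta=\log|A|-\frac{\mathbf H(X\mid T)}n.$$
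Adjoining a form with $\xi\in B_L$ to $T$ lowers $\mathbf H(X\mid T)$ by
$$\mathbf I(X:\langle\xi\rangle\mid T)=\mathbf H(\langle\xi\rangle\mid T)-\log|A|\le w.\tag{4}$$

Start with $X$ uniform on $A^{n_0}$, trivial $T$, and $L=L_0$. The Plünnecke–Ruzsa inequality $|aA-bA|\le K^{a+b}|A|$ gives $w\le\beta$ and $\operatorname{ex}(\pm Y;Y)\le\beta$. Thus $s\ge365$ and $\Delta=0$.

Step $i=0,1,\dots$ will begin with a state satisfying
$$n=8^in_0,\qquad L\le2^iL_0,\qquad s\ge2,\qquad\Delta\le(1-2^{-i})\beta.$$

*Conditioning.* Condition (i) of Lemma 3 holds with $B=B_{L-1}$, $F=\log|A|+w$ and $\delta=\beta$. If (ii) fails, adjoin the three offending forms to $T$ and decrease $L$ by one. The width falls by more than $\beta$, so the surplus does not fall. Repeat until (ii) holds. The process stops because $L\ge s\ge2$ throughout.

Now apply Lemma 3 to obtain $T^+$ and $W$. In terms of the value of $L$ at the start of the step, we have adjoined at most $3L$ forms, each costing at most $w\le\beta L$ by (4). The deficit has therefore grown by at most
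$$3\beta L^2/n\le2^{-i-1}\beta.$$
This is the bound required for the next step. In particular the deficit given $T^+$ is at most $\beta$.

Below, $L,w,s$ denote the values at which Lemma 3 was applied. Replicate with $N=8$, and choose the new value of $L$ in one of two ways.

*Short step: $L^*=L-1$.* By (2) and Lemma 1(a), $w^*\le w+160\beta$. Hence
$$s^*\ge s-161.\tag{5}$$

*Long step: $L^*=2L-2$.* Put $Q=2^{L-1}$. Every $\xi\in B_{2L-2}$ can be written as $\eta+Q\eta'$ with $\eta,\eta'\in B_{L-1}$. All quantities in this calculation are conditional on $T^+$.

Some coordinate $X_j$ has entropy at least $\log|A|-\beta$. Since $X_j+Y\in A+A$, it satisfies $\operatorname{ex}(Y;X_j)\le k+\beta\le2\beta$. By Lemma 1(b),(d), the short-step bound, and Lemma 3,
$$\begin{aligned}\operatorname{ex}(Q\eta'\cdot X^*;W)&\le\operatorname{ex}(Q\eta'\cdot X^*;QY)+\operatorname{ex}(QY;QX_j)+\operatorname{ex}(QX_j;W)\\&\le(w+160\beta)+2\beta+20\beta.\end{aligned}$$
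Also $\operatorname{ex}(\eta\cdot X^*+Y;W)\le160\beta$ and $\operatorname{ex}(W;W)\le20\beta$. Lemma 1(e) gives $\operatorname{ex}(\xi\cdot X^*+Y;W)\le w+362\beta$. Thus $w^*\le2w+362\beta$, and
$$s^*\ge2s-364.\tag{6}$$

*The schedule.* Choose $p$ with $162R\le2^p<324R$. Perform $p$ long steps and then $R$ short steps. By (6), the surplus after $i\le p$ steps is at least $364+2^i$. By (5), it stays at least $2^p-161R\ge R$ during the short steps. So all the steps are permitted.

Throughout, $L\le2^pL_0=O(R)$, and at the end $L\ge s\ge R$. Take $W$ from the last step. Then (a) is the deficit bound, (b) follows from $w\le\beta L$, and (c) is (2). ∎

## 6. Proof of Theorem B

Here $G$ is finite. Apply Proposition 5 with $R=\max(2,\lceil\log_2m\rceil)$. Coefficients matter only modulo $m$, so (c) holds for all $\eta\in\mathbb Z^n$.

By (a), some coordinate satisfies $\operatorname{ex}(Y;X_j\mid T)=O(k)$. Write $W=\xi\cdot X+Y$. For every integer $q$, Lemma 1 gives, conditionally on $T$,
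$$\operatorname{ex}(qW;W)\le\operatorname{ex}(q\xi\cdot X;W)+\operatorname{ex}(qY;qX_j)+\operatorname{ex}(qX_j;W)=O(k).$$
Taking $\eta=0$ in (c) also gives $\operatorname{ex}(Y;W\mid T)=O(k)$.

Every conditional law of $W$ has entropy at least $\log|A|$. By Markov's inequality, one such law $V$ satisfies
$$\mathbb E_{q\in\mathbb Z/m\mathbb Z}\operatorname{ex}(qV;V)+\operatorname{ex}(V;V)+\operatorname{ex}(Y;V)=O(k),\qquad\mathbf H(V)\le\log|A|+O(Rk).$$
Apply Lemma 1(e) to $qV=q'V+(q-q')V$ and average over $q'$. This shows that $\operatorname{ex}(qV;V)=O(k)$ for every $q$.

Proposition 4 now supplies $H$ with $d(V;U_H)=O(k)$. By (1), $|H|\le K^{O(\log m)}|A|$ and
$$\mathbf H(Y\bmod H)\le\operatorname{ex}(Y;V)+\operatorname{ex}(V;U_H)=O(k).$$
Hence some coset of $H$ contains $M\ge K^{-O(1)}|A|$ points of $A$. It follows that $A$ meets at most $|A+A|/M\le K^{O(1)}$ cosets.

For the second assertion, if $|H|>|A|$, pass to a subgroup of $H$ with size in $(|A|/m,|A|]$. ∎

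## 7. Proof of Theorem C

Apply Proposition 5 with $R=\lceil C\log(\ell\log_2K)\rceil$. By (b) and (c), there is $w$ with $k\le w=O(Rk)$ such that
$$\mathbf H(\langle\xi\rangle\mid T)\le\log|A|+w\qquad\text{for all }\xi\in\{-1,0,1\}^n.$$
If the absolute constant $C$ is large enough, then $n\ge8^R\ge256\ell^2w$.

**A coupling.** Let $\xi$ be independent of $(X,T,Y)$, with independent coordinates equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Put $S=\xi\cdot X+Y$. Let $X'$ be a conditionally independent copy of $X$ given $(T,\xi,S)$, and put $D=X-X'$. Then $\xi\cdot D\in A-A$ always, and
$$\mathbf I(X':X,\xi\mid T)\le\mathbf I(X':\xi,S\mid T)=\mathbf I(X:S\mid T,\xi)\le w.$$
Since $\xi$ is independent of $(X,T)$, it follows that
$$\mathbf I(X:X'\mid T)\le w,\qquad\mathbf I(\xi:D)\le\mathbf I(\xi:X'\mid X,T)\le w.\tag{7}$$

For fixed $z\in G^n$, let $p(z)=\mathbb P(\xi\cdot z\in A-A)$. Given $D=z$, the variable $\xi$ is supported on a set of unconditional probability $p(z)$. So the relative entropy of its conditional law is at least $\log(1/p(z))$. Averaging and using (7) gives $\mathbb E\log(1/p(D))\le w$.

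**Choosing a coordinate.** Give the compact dual group $\widehat G$ its Haar probability measure. Let $\nu$ be the probability measure with density $|\widehat{1_{A+A}}|^2/|A+A|$, which is at most $K|A|$. We have
$$\int\gamma(x)\,d\nu(\gamma)=\frac{|(A+A)\cap(A+A+x)|}{|A+A|}.$$
This is always nonnegative, and it is at least $1/K$ for $x\in A-A$. Define
$$\Phi_j=\int\prod_{i\le j}\frac{1+\operatorname{Re}\gamma(D_i)}2\,d\nu(\gamma).$$
Since $\mathbb E_\xi\gamma(\xi\cdot z)=\prod_i\frac12(1+\operatorname{Re}\gamma(z_i))$ for fixed $z$, we have $1=\Phi_0\ge\dots\ge\Phi_n\ge p(D)/K$. Therefore
$$\sum_j\mathbb E\log(\Phi_{j-1}/\Phi_j)=\mathbb E\log(1/\Phi_n)\le2w.$$
By Proposition 5(a), (7) and the chain rule,
$$\sum_j\bigl(\log|A|-\mathbf H(X_j\mid X_{<j},X',T)\bigr)=O(nk).$$

By Markov's inequality we can fix $j$ and a value of $(X_{<j},X',T)$ so that, under this conditioning,
$$\mathbf H(X_j)\ge\log|A|-O(k),\qquad\Phi_{j-1}\ge e^{-8w},\qquad\mathbb E\log(\Phi_{j-1}/\Phi_j)\le8w/n.$$

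**The subset.** The probability measure
$$d\mu=\Phi_{j-1}^{-1}\prod_{i<j}\frac{1+\operatorname{Re}\gamma(D_i)}2\,d\nu$$
is now fixed, and its density is at most $e^{9w}|A|$. The function $\|x\|=(\int|\gamma(x)-1|^2d\mu)^{1/2}$ is symmetric and subadditive on $G$. Moreover,
$$\tfrac14\|X_j-X'_j\|^2=1-\Phi_j/\Phi_{j-1}\le\log(\Phi_{j-1}/\Phi_j).$$
So $X_j$ lies with probability at least $1/2$ in
$$A_0=\{a\in A:\|a-X_j'\|^2\le64w/n\}.$$
Consequently $\mathbf H(X_j)\le\log2+\frac12\log|A_0|+\frac12\log|A|$, which gives $|A_0|\ge K^{-O(1)}|A|$.

Every $x\in\ell A_0-\ell A_0$ has $\|x\|\le16\ell\sqrt{w/n}\le1$, so $\operatorname{Re}\int\gamma(x)\,d\mu\ge1/2$. By Plancherel's theorem, $\sum_x|\int\gamma(x)\,d\mu|^2\le e^{9w}|A|$. Hence $|\ell A_0-\ell A_0|\le4e^{9w}|A|$. ∎

## 8. Reducing the rank

Weak PFR is deduced in [GMT] by reduction modulo $2$. To obtain the sharp leading constant, we consider many binary digits at once.

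**Proposition 6.** Let $J$ be an integer larger than a suitable absolute constant. Let $X$ be a $\mathbb Z^N$-valued random variable with support $\Sigma$, satisfying
$$\operatorname{ex}(-X;X)+\operatorname{ex}(2X;X)\le\kappa,\qquad\operatorname{ex}(X;2^JX)\le Jk+\kappa.$$
Then there is a subgroup $\Lambda$, generated by elements of $\Sigma-\Sigma$, with
$$\mathbf H(X\bmod\Lambda)\le J^2\kappa,\qquad(\log2)\operatorname{rank}\Lambda\le k+O((k+\kappa)/J).$$

*Proof.* For a subgroup $M$ with quotient map $\pi$, put
$$h(M)=\mathbf H(\pi X),\qquad a(M)=d(\pi X;\pi X),\qquad b(M)=\operatorname{ex}(2\pi X;\pi X).$$
By Lemma 1(d), neither $a$ nor $b$ decreases when $M$ shrinks, and $a+b\le\kappa$.

Let $\lambda=J^{-2}$, and choose $\Lambda$ maximising $a+b-\lambda h$. Replacing $M$ by the group generated by $M\cap(\Sigma-\Sigma)$ preserves $h$ and does not decrease $a+b$. So a maximiser exists, and we may take it to be generated by elements of $\Sigma-\Sigma$.

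Comparison with $\mathbb Z^N$ gives $h(\Lambda)\le J^2\kappa$. For $M\subset\Lambda$ write $x(M)=h(M)-h(\Lambda)$. Maximality gives
$$a(M)-a(\Lambda)\le\lambda x(M),\qquad b(M)-b(\Lambda)\le\lambda x(M).\tag{8}$$

*The first digit has small entropy.* Put $u_j=h(2^{j+1}\Lambda)-h(2^j\Lambda)$. Since $\mathbf H(2^JX\bmod2^J\Lambda)=h(\Lambda)$, Lemma 1(a),(d) gives
$$u_0+\dots+u_{J-1}=x(2^J\Lambda)\le Jk+\kappa.\tag{9}$$

Let $M=2^j\Lambda$ and $Z=X+2X'$, with $X'$ an independent copy of $X$. The pair $(X,X'\bmod M)$ determines $Z\bmod2M$. Hence
$$\begin{aligned}u_{j+1}+b(4M)-b(2M)&=\mathbf H(Z\bmod4M\mid Z\bmod2M)\\&\ge\mathbf H(Z\bmod4M\mid X,\,X'\bmod M)=u_j.\end{aligned}$$
Telescoping and using (8) and (9), we obtain $u_0\le u_j+\lambda(Jk+\kappa)$ for all $j<J$. Averaging over $j$ gives
$$u_0\le(k+\kappa/J)(1+1/J).\tag{10}$$

*The first digit controls the rank.* Suppose that $2\Lambda\subset M\subset\Lambda$. Let $X_t$ be $X\bmod M$ conditioned on $X\bmod\Lambda=t$, translated into the $\mathbb F_2$-vector space $\Lambda/M$. Then $\mathbb E\,\mathbf H(X_t)=x(M)$. Fibring and (8) give $\mathbb E\,d(X_t;X_{t'})\le\lambda x(M)$.

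Fix $t'$ with $\mathbb E_td(X_t;X_{t'})\le\lambda x(M)$, so that $d(X_{t'};X_{t'})\le2\lambda x(M)$. Proposition 4 and the triangle inequality give a subgroup $M'/M$ of $\Lambda/M$ with $\mathbb E\,d(X_t;U_{M'/M})=O(\lambda x(M))$. By (1), for an absolute constant $C$,
$$x(M')\le C\lambda x(M),\qquad\log[M':M]\le(1+C\lambda)x(M).$$

We may assume that $C\lambda\le1/2$. Iterate from $M=2\Lambda$. There are only finitely many intermediate subgroups, so we reach one with $x(M)=0$. This means that $\Lambda\cap(\Sigma-\Sigma)\subset M$, and hence $M=\Lambda$. Summing the geometric series gives
$$(\log2)\operatorname{rank}\Lambda=\log[\Lambda:2\Lambda]\le\frac{1+C\lambda}{1-C\lambda}\,u_0.$$
Now use (10). ∎

## 9. Proof of Theorem A

We pass from slow growth to a lattice by a standard Bohr set argument; compare [GR, Sa].

**Lemma 7.** Let $q,t\ge1$ be integers and $\ell=6tq(q+1)$. Let $0\in S=-S\subset G$ be finite, with $|\ell S|\le2^q|S|$. Then there are a finite subgroup $H$, a lattice $\Lambda_0$ in a finite-dimensional normed space with closed unit ball $\mathcal B$, and a homomorphism $\psi:\Lambda_0\to G/H$, such that:

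* $\psi$ is injective on $\Lambda_0\cap\mathcal B$;
* $|H|\,|\Lambda_0\cap\mathcal B|\le8|\ell S|$;
* the image of $S$ in $G/H$ lies in $\psi(\Lambda_0\cap t^{-1}\mathcal B)$.

*Proof.* By pigeonholing, some $1\le i\le6tq$ satisfies
$$|(i+1)S|\le2^{1/(6t)}|iS|\le\bigl(1+\tfrac1{6t}\bigr)|iS|.$$
Let $f=1_{iS}/|iS|$ and $\Gamma=\{\gamma:|\widehat f(\gamma)|\ge1/2\}$. Translation by $s\in S$ moves $f$ by at most $1/(3t)$ in $\ell^1$. So for $\gamma\in\Gamma$ we have $|\gamma(s)-1|\le2/(3t)$, and hence $|\arg\gamma(s)|\le\pi/(3t)$.

The $(q+1)$-fold convolution of $f$ is supported in $\ell S$, so $\int|\widehat f|^{2q+2}\ge1/|\ell S|$. The complement of $\Gamma$ contributes at most $4^{-q}/|S|\le1/(2|\ell S|)$. Thus $\Gamma$ has measure at least $1/(2|\ell S|)$. Plancherel's theorem applied to $1_\Gamma$ now shows that
$$E=\{x\in G:\operatorname{Re}\gamma(x)\ge1/2\text{ for all }\gamma\in\Gamma\}$$
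has at most $8|\ell S|$ elements. Let $H\subset E$ be the annihilator of $\Gamma$.

Let $\Lambda_0\subset\ell^\infty(\Gamma)$ be generated by the vectors $\theta(s)=(\frac3\pi\arg\gamma(s))_{\gamma\in\Gamma}$ for $s\in S$. These have norm at most $1/t$. If $v=\sum c_s\theta(s)$ and $x=\sum c_ss$, then $\gamma(x)=\exp(\mathrm i\pi v_\gamma/3)$ for all $\gamma\in\Gamma$. So $\psi(v)=x+H$ is a well-defined homomorphism.

Its kernel lies in $(6\mathbb Z)^\Gamma$, so it is injective on the unit ball. If $\|v\|\le1$, then $x+H\subset E$. This proves the size bound, which also shows that $\Lambda_0$ is discrete. Hence $\Lambda_0$ is a lattice in its span. ∎

**Step 1: a subset with controlled dilates.** Choose a nonempty $A'\subset A$ minimising $|A'+A|/|A'|$. Petridis's lemma [Pe] states that $|A'+A+U|\le K|A'+U|$ for every finite $U$. In particular $|A'|\ge|A|/K$ and $|A'+A'|\le K|A'|$.

Let $H$ be any finite subgroup, and use bars for images in $G/H$. The homomorphism $\phi(x)=2^j\bar x$ has finite kernel, because $G$ is finitely generated. For finite $U\subset G/H$ we therefore have
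$$|\phi(A')+\phi(A')+U|\le K|\phi(A')+U|.$$
Indeed, split $U$ among the cosets of $\phi(G)$, translate each part into $\phi(G)$, and apply Petridis's lemma to its preimage.

It follows that $|2^{j+1}\cdot\bar A'+U|\le K|2^j\cdot\bar A'+U|$. Hence, for every $J$,
$$|\bar A'+2^J\cdot\bar A'|\le K^J|\bar A'+\bar A'|\le K^{J+1}|\bar A'|.\tag{11}$$

**Step 2: lifting to a lattice.** For a large absolute constant $C$, set
$$J=\lceil C/\varepsilon\rceil,\quad t=2^{J+1},\quad q=\lceil Ck\log(t\log_2K)\rceil,\quad\ell=6tq(q+1).$$
Apply Theorem C to $A'$, obtaining $A_0\subset A'$ with $|A_0|\ge K^{-O(1)}|A|$. For $S=A_0-A_0$ we have
$$|\ell S|\le(\ell\log_2K)^{O(k)}|S|\le2^q|S|.$$
The last inequality holds for large $C$, since $\log(\ell\log_2K)=O(\log C+\log(t\log_2K))$. Let $H,\Lambda_0,\mathcal B,\psi$ be given by Lemma 7.

Fix $a_0\in A_0$, let $Z$ be uniform on $A_0$, and let $X\in\Lambda_0\cap t^{-1}\mathcal B$ be the lift of $\bar Z-\bar a_0$. Let $(X',Z')$ be an independent copy of $(X,Z)$. For $|c|\le2^J$ the variable $X+cX'$ lies in $\mathcal B$, so it has the same entropy as $\bar Z+c\bar Z'$. For $c\in\{-1,2\}$, Lemma 1(d) and Plünnecke–Ruzsa therefore give
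$$\operatorname{ex}(cX;X)\le\operatorname{ex}(cZ;Z)\le\log(K^3|A|/|A_0|)=O(k).$$

Each coset of $H$ contains at most $|A'+A'|/|\bar A'|$ points of $A'$. Hence $\mathbf H(2^JX)=\mathbf H(\bar Z)\ge\log|\bar A'|-O(k)$. Together with (11), this gives $\operatorname{ex}(X;2^JX)\le Jk+O(k)$.

**Step 3: covering.** Apply Proposition 6 with $\kappa=O(k)$. It gives $\Lambda\subset\Lambda_0$, generated by vectors in $\mathcal B$, of rank
$$r\le\log_2K+O(k/J)\le(1+\varepsilon)\log_2K.$$
Some coset of $\Lambda$ contains $X$ with probability at least $K^{-O(J^2)}$. The corresponding set $A_1\subset A_0$ satisfies $|A_1|\ge K^{-O(J^2)}|A|$ and $\bar A_1-\bar A_1\subset\psi(\Lambda\cap\mathcal B)$. By Ruzsa's covering lemma, $A$ is covered by at most $|A+A_1|/|A_1|\le K^{O(J^2)}$ translates of $A_1-A_1$.

**Step 4: the progression.** We use the sharp discrete John theorem of [HK2], and recall a proof from classical geometry of numbers. Identify $\Lambda$ with $\mathbb Z^r$ and restrict $\mathcal B$ to its span. By Minkowski's second theorem and Mahler's basis theorem, the dual lattice has a basis $f_1,\dots,f_r$ whose dual norms satisfy
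$$\prod_i\|f_i\|_*\le2^rr!/\operatorname{vol}(\mathcal B^\circ).$$
Each $\|f_i\|_*$ is at least $1$, because $\Lambda\cap\mathcal B$ spans. The set $\{v\in\Lambda:|f_i(v)|\le\|f_i\|_*\text{ for all }i\}$ is a progression of rank $r$ containing $\Lambda\cap\mathcal B$. Its volume is at most
$$3^r\prod_i\|f_i\|_*\le3^r(r!)^3|\Lambda\cap\mathcal B|.$$
Here we used Mahler's bound $\operatorname{vol}(\mathcal B)\operatorname{vol}(\mathcal B^\circ)\ge4^r/(r!)^2$ and van der Corput's bound $\operatorname{vol}(\mathcal B)\le2^r|\Lambda\cap\mathcal B|$.

Apply $\psi$ and lift the generators to $G$. This gives a progression $P$ of rank $r$ with $A_1-A_1\subset H+P$ and
$$|H|\operatorname{vol}P\le3^r(r!)^3\cdot8\cdot2^qK^2|A|\le K^{O(\log\log3K+1/\varepsilon)}|A|.\qquad∎$$

## 10. Proof of Theorem D

**Part 1.** As in [LR], we use a ball in a random lattice, but with a much smaller radius. Fix $\varepsilon$, put $M=(16\varepsilon)^{-1/2}>2$, and let $N\to\infty$. Let $L\subset\mathbb R^N$ be a Haar-random unimodular lattice, and let $x$ be uniform in $\mathbb R^N/L$. Let $B$ be the centred Euclidean ball of volume $V=M^N$. Its radius is $R=O(M\sqrt N)$. Put
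$$A=(L+x)\cap B,\qquad K=2^{(1-2\varepsilon)N}.$$
An affine change of coordinates places $A$ in $\mathbb Z^N$.

Siegel's formula $\mathbb E\sum_{z\in L\setminus\{0\}}f(z)=\int f$ shows that $|A|$ has mean and variance $V$. So $|A|\ge V/2$ with probability $1-o(1)$.

For $u,v\in B$, the parallelogram law gives either $|u+v|\le2R\sqrt{1-4\varepsilon}$ or $|u-v|\le R/M$. Sums of the first kind lie in $L+2x$, so their expected number is at most $2^N(1-4\varepsilon)^{N/2}V$. A ball of radius $R/M$ has volume $1$, so the expected number of pairs of the second kind is at most $2V$. Hence $\mathbb E|A+A|=o(KV)$, and $|A+A|\le K|A|$ with probability $1-o(1)$.

We use two published results.

* Shapira and Weiss [SW, Proposition 3]: for an absolute constant $C_1$, with probability $1-o(1)$, every sublattice of $L$ of each rank $1\le j<N$ has covolume at least $(N/C_1)^{j(N-j)/(2N)}$.
* Regev and Stephens-Davidowitz [RS]: if a lattice $L'$ has rank at most $N$ and all its sublattices have covolume at least $1$, then $\sum_{z\in L'}e^{-\pi\tau^2|z|^2}\le3/2$, where $\tau=10(\log N+2)$.

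Let $E$ be a linear subspace of dimension at most $(1+\varepsilon)\log_2K\le(1-\varepsilon)N$. By the first result, the second applies to $\sigma^{-1}(L\cap E)$ with $\sigma=(N/C_1)^{\varepsilon/2}$. Therefore each translate of $E$ contains at most
$$|L\cap E\cap2B|\le\tfrac32\exp(4\pi\tau^2R^2/\sigma^2)=e^{o(N)}$$
points of $A$. A cover thus needs at least $M^{N-o(N)}\ge K^{\log_2M}$ subspaces. Finally, $\log_2M=\frac12\log_2(1/\varepsilon)-2$.

**Part 2.** Lovett and Regev [LR, Theorem 1.4] give, for each $c\ge1$ and large $N$, a subset $A$ of a rank $N$ lattice with doubling at most $K=5^N$ and the following property. Every progression of rank at most $cN$ and size at most $|A|$ contains at most $N^{-\Omega_c(N)}|A|$ points of $A$.

By repeated bisection, any progression $P$ splits into at most $1+3\operatorname{vol}(P)/|A|$ progressions of the same rank and volume at most $|A|$. A cover by $K^C$ translates of $P$ therefore forces $\operatorname{vol}P\ge N^{\Omega_C(N)}|A|$.

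**Part 3.** Let $m$ be prime, $M=\lfloor\sqrt m\rfloor$, and $A=\{0,\dots,M-1\}^N\subset\mathbb F_m^N$, with $K=2^N$. A subspace of size at most $|A|$ has dimension $j\le N/2$. Points of any one of its cosets are determined by some $j$ coordinates, so the coset contains at most $M^j$ points of $A$. At least $M^{N/2}=K^{(\log_2M)/2}$ cosets are needed. ∎
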